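\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcounter{paraga}[section]
\newcommand{\paraga}{\medskip\addtocounter{paraga}{1}\noindent{\bf\arabic{paraga}.}\ }
\def\R{\mathbb R}\def\T{\mathbb T}\def\Z{\mathbb Z}
\def\eps{\varepsilon}
\def\by{\mathbf y}\def\bet{\boldsymbol\eta}

\title{\textbf{Effective instability for prevalent non-convex Hamiltonians}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Nekhoroshev's theorem confines the actions of a near-integrable system to a distance $\eps^b$ for a time $\exp(\eps^{-a})$. For quasi-convex systems with $n$ degrees of freedom, the best $a$ is of order $1/n$, and $b$ can be taken close to $1/2$. For generic systems the known exponents are far smaller. We prove that a loss is unavoidable, and that the signature of the Hessian forces it. If the energy surface of a prevalent integrable Hamiltonian has, at one point, $w$ principal curvatures of each sign, then $a=O(1/(nw))$ and $b=O(1/w)$ for Gevrey perturbations. In particular $a=O(n^{-2})$ when the signature is balanced. The proof constructs orbits whose actions drift by a distance of order one, and it applies to finitely differentiable perturbations as well.
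\end{abstract}

\section{Introduction}

\paraga Let $H(\theta,I)=h(I)+f(\theta,I)$ be a Hamiltonian in angle-action coordinates $(\theta,I)\in\T^n\times\R^n$, with $f$ of size $\eps$. If $h$ is steep and the system is $\alpha$-Gevrey, then all solutions satisfy
\begin{equation}\label{nek}
|I(t)-I(0)|\le C\eps^b,\qquad |t|\le\exp(C^{-1}\eps^{-a/\alpha}),
\end{equation}
for some positive exponents $a$ and $b$. The analytic case $\alpha=1$ is Nekhoroshev's theorem \cite{Nek77,Nek79}; for $\alpha>1$ see \cite{MS02,BF17}. For $C^k$ perturbations the time becomes a power of $1/\eps$, whose exponent grows like $ak$ \cite{Bou10,BMM22}.

\paraga For quasi-convex $h$ the exponents are well understood. One can take $a=b=1/(2n)$ \cite{LN92,Pos93,MS02}, and $b$ can be brought close to $1/2$ by lowering $a$. In the analytic case $a$ can be brought close to $1/(2(n-2))$ \cite{BM11,ZZ17}. Examples of Arnold diffusion \cite{MS02,LM05,Zha11} show that the order $1/n$ cannot be improved.

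\paraga The point of steepness, however, is that it is generic \cite{Nek73,Bar24}, which quasi-convexity is not. Here much less is known. The exponent $a$ of \cite{GCB16} is inversely proportional to a product of $n-2$ steepness indices. Niederman \cite{Nie07}, Bounemoura--Niederman \cite{BN12} and Bounemoura \cite{Bou11} looked for exponents valid on a prevalent set of integrable Hamiltonians, and their values decay faster than exponentially in $n$.

All these are lower bounds, and they leave open the possibility that a generic Hamiltonian is as stable as a convex one. The classical examples of fast drift \cite{Nek79,BK14} are not steep, hence exceptional. Yu and Li \cite{YL26} recover the convex time for analytic systems with indefinite Hessians, after removing a set of initial actions of volume $O(\sqrt\eps)$. Cosserat and Marco \cite{CM26} list as open both the mechanism of instability in steep systems and the optimality of their exponents.

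\paraga In this paper we bound the exponents from above, for a prevalent $h$ given in advance. The \emph{index} of $h$ at a non-critical point $I$ is the smaller of the numbers of positive and of negative eigenvalues of $d^2h(I)$ on $\ker dh(I)$. It lies between $0$ and $(n-1)/2$, and it vanishes for quasi-convex functions.

\begin{theorem}\label{main1}
Let $\alpha>1$ and let $h_0$ be an $\alpha$-Gevrey function on a ball of $\R^n$. For almost every polynomial $P$ of degree at most $n$, the Hamiltonian $h=h_0+P$ has the following property. If $h$ has index $w\ge6$ at some point, and if (\ref{nek}) holds near this point for all small $\alpha$-Gevrey perturbations, with $a,b>0$, then
\[ a\le\frac{28}{n(w-1)},\qquad b\le\frac{2}{w-1}. \]
\end{theorem}

\begin{theorem}\label{main2}
Let $h_0$ be a $C^\infty$ function on a ball of $\R^n$. For almost every polynomial $P$ of degree at most $n$, the Hamiltonian $h=h_0+P$ has the following property. If $h$ has index $w\ge6$ at some point, then for every $k$ and every small $\eps$ there is a perturbation of $C^k$ norm at most $\eps$ with an orbit whose actions drift, by a distance independent of $\eps$, in a time
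\[ O\big(\eps^{-\kappa-28k/(n(w-1))}\big). \]
Here $\kappa$ depends only on $n$.
\end{theorem}

Both follow from Theorems~\ref{thmpreva}, \ref{thmG} and \ref{thmC} below, which give better constants. For instance, the convex value $a=1/(2n)$ is impossible as soon as $w\ge10$ and $n\ge43$, and for $w\sim n/2$ we obtain $a\le(64/5+o(1))n^{-2}$.

We do not prove matching stability estimates, so the exact order of the generic exponents is not determined here. Our perturbations are not analytic, although $h$ may be.

\paraga The mechanism is the following. A large index forces $h$ to be flat to an order $m\approx w/2$ along some curves contained in rational affine subspaces, and these curves form a family whose dimension $\sigma$ is comparable to $n$. Moving a distance $\rho$ along one of them costs an energy $\rho^m$, but changes the frequency by $\rho$. An orbit can therefore move the frequency far enough to reach resonances of order only $\rho^{-1/\sigma}$. By visiting them in a suitable order, it travels along the family. The order of the visits is dictated by a horseshoe, housed in three pairs of degrees of freedom on which $h$ is indefinite.

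The idea of driving actions by a Bernoulli shift is not new: see Moeckel \cite{Moe02}, Marco--Sauzin \cite{MS04} and Gelfreich--Turaev \cite{GT17}. The use of Gevrey cut-offs to obtain exactly solvable models goes back to Herman, Marco and Sauzin \cite{MS02}. In our setting the indefinite signature lets the horseshoe act without any reaction on its own motion, which reduces the problem to one of control.

\section{Main results}

We write $\T=\R/\Z$, and $B$ denotes an open ball of $\R^n$. Norms of vectors are Euclidean.

\paraga We begin with the condition on $h$. A point $I\in B$ is \emph{regular} if $dh(I)\ne0$ and $d^2h(I)$ is non-degenerate on $\ker dh(I)$. This is the iso-energetic non-degeneracy condition.

\begin{definition}\label{flat}
Let $m\ge4$ and $\sigma\ge2$, and set $N=m+\sigma$, $d=n-N$. A regular point $I_*$ is a flat point of type $(m,\sigma)$ if there are affine coordinates $(x,Y,J)\in\R\times\R^{d-1}\times\R^N$, vanishing at $I_*$, with the following properties.
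\begin{itemize}
\item[(F1)] We have $\partial_Yh(0)=0$, and $\partial_Y^2h(0)$ is non-degenerate with at least three eigenvalues of each sign. We denote by $\bar h(x,J)$ the value of $Y\mapsto h(x,Y,J)$ at its critical point near $0$.
\item[(F2)] We have $\partial_x^j\bar h(0)=0$ for $1\le j<m$.
\item[(F3)] The vectors $\partial_J\partial_x^j\bar h(0)\in\R^N$, $0\le j<m$, are linearly independent.
\end{itemize}
The flat point is rational if $\ker dJ$ is spanned by integer vectors.
\end{definition}

This is a stable singularity, of a kind that steep functions may well have. Our first result says that a large index makes it unavoidable.

\begin{theorem}\label{thmpreva}
Let $h_0\in C^\infty(B)$. For almost every polynomial $P$ of degree at most $n$, and for every $p\ge1$, the flat points of $h_0+P$ of type
\[ (m,\sigma)=(2p+2,\;n-3p-8) \]
are dense in the open set where the index of $h_0+P$ is at least $4p+2$. Moreover, having a flat point of a given type $(m,\sigma)$ is an open condition in the $C^{m+1}$ topology.
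\end{theorem}

So, among the Hamiltonians whose index is somewhere at least $4p+2$, those with such a flat point form an open dense set, which is prevalent in the sense of \cite{HSY92}.

\paraga For $\alpha>1$ and $L>0$ we use the Gevrey norm
\[ |f|_{\alpha,L}=\sum_{l}L^{|l|\alpha}(l!)^{-\alpha}\sup|\partial^lf|, \]
and we call $f$ $\alpha$-Gevrey if this is finite for some $L$.

\begin{theorem}\label{thmG}
Let $\alpha>1$ and let $h$ be $\alpha$-Gevrey. Let $U\subset B$ be a neighbourhood of a flat point of type $(m,\sigma)$, and set
\[ a=\frac{2}{m\sigma},\qquad b=\frac1m. \]
There are $L,c,\eps_0>0$ such that, for every $\eps\in(0,\eps_0]$, each of the following holds for some $f$ with $|f|_{\alpha,L}\le\eps$ and some solution of $h+f$ whose actions stay in $U$ on $[0,T]$:
\begin{itemize}
\item[(i)] $|I(T)-I(0)|\ge c$, with $0<T\le\exp(c^{-1}\eps^{-a/\alpha})$;
\item[(ii)] $|I(T)-I(0)|\ge c\,\eps^b$, with $0<T\le\eps^{-1}$.
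\end{itemize}
If $h$ is analytic, $L$ can be prescribed.
\end{theorem}

To deduce Theorem~\ref{main1}, take $p=\lfloor(w-2)/4\rfloor$. The exponents in (\ref{nek}) can then be no larger than
\begin{equation}\label{values}
a=\frac1{(p+1)(n-3p-8)},\qquad b=\frac1{2p+2}.
\end{equation}
It remains to note that $p+1\ge(w-1)/4$, and that $n\ge8p+5$ gives $n-3p-8\ge n/7$.

A small index does not rule out such bounds. For $n\ge15$, $N=n-7$ and $m=\lfloor N/2\rfloor$, the polynomial
\[ x^m+\sum_{j=1}^{m}J_jx^{j-1}+y\cdot y'+\frac12\sum_{j=3}^NJ_j^2,\qquad y,y'\in\R^3, \]
has index $4$ and a flat point of type $(m,N-m)$ at the origin. Hence $a\le(8+o(1))n^{-2}$ on a neighbourhood of this polynomial.

We should also explain why we perturb $h_0$ by polynomials, and not by linear forms as in \cite{Bou11}. The function $I_1I_2-\xi\cdot I$ is constant on the line $I_2=\xi_1$, along which $\eps\sin2\pi\theta_1$ produces a drift at speed $2\pi\eps$. This happens for every small $\xi$, so Theorem~1.1 of \cite{Bou11} cannot hold as stated. Likewise, a rational flat point is a degenerate critical point of $h$ on a rational affine subspace. It contradicts the Diophantine Morse condition of \cite[Definition~2.1]{Bou11}, which by Lemma~\ref{persist} below is therefore not prevalent. The genericity of exponential stability is not in question, since it follows from that of steepness.

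\paraga In the finitely differentiable case we measure $f$ in the $C^k$ norm $|f|_k$. Theorem~\ref{main2} follows, again through (\ref{values}), from the next statement.

\begin{theorem}\label{thmC}
Let $h\in C^\infty(B)$, and let $U$, $a$, $b$ be as in Theorem~\ref{thmG}. There is $\kappa$, depending only on $n$, with the following property. For every $k\ge2$ there are $c,\eps_0>0$ such that (i) and (ii) hold with $|f|_k\le\eps$, the time in (i) being
\[ T\le c^{-1}\eps^{-\kappa-ak}. \]
\end{theorem}

\paraga We write $A\lesssim A'$ if $A\le CA'$ for a constant independent of the parameters $\eps,\rho,\mu,K$ introduced below. The parameters $\eps$ and $\rho$ are always assumed small enough. Auxiliary functions are chosen Gevrey of a fixed order $\alpha'>1$, with $\alpha'<\alpha$ in the Gevrey case. We fix such a function $\beta\ge0$, supported in $(0,1/2)$, with $\int\beta=1$.

\section{Analytical part}

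In this section $I_*$ is a rational flat point and $h(I_*)=0$. We first put $h$ in normal form. We then show that an autonomous perturbation can execute any sequence of controls, and finally we choose the harmonics that will move the actions.

\subsection{Normal form}

We use actions $(x,\by,J)$ and conjugate variables $(q,\bet,\varphi)$, where $\varphi\in\T^N$ and
\[ \by=(y,y',y''),\quad\bet=(\eta,\eta',\eta'')\quad\text{lie in}\quad\R^3\times\R^3\times\R^{d-7}. \]
Let $\mathcal V_r$ be the domain defined by $|(q,\bet,x,\by,J)|<r$, with $\varphi$ arbitrary.

\begin{lemma}\label{normal}
After a linear change of the coordinate $J$, there is for small $r$ a symplectic embedding $\Psi:\mathcal V_r\to\T^n\times B$ such that
\[ h\circ\Psi=\bar h(x,J)+y\cdot y'+Q''(y''), \]
with $Q''$ a quadratic form. Its action component is a diffeomorphism $I=\Phi(x,\by,J)$ with $\Phi(0)=I_*$, and $J$ is an affine function of $I$. If $h$ is Gevrey or analytic, so are $\Psi$ and $\Psi^{-1}$, with the same order.
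\end{lemma}

\begin{proof}
A matrix of $GL_n(\Z)$ induces a symplectic change of variables, so we may assume $\ker dJ=\R^d\times\{0\}$. Split $I=(I',I'')$ and $\theta=(\theta',\theta'')$ accordingly. A linear change of $J$ does not affect (F1)--(F3), so we may take $J=I''-I''_*$.

By (F1) and the Morse lemma with parameters (Lemma~\ref{morse}), there is a local diffeomorphism $\Phi=(\Phi'(x,\by,J),\,I''_*+J)$ which gives $h$ the required form. For small $\theta'$ and arbitrary $\theta''$, set
\[ (q,\bet)={}^t(\partial_{(x,\by)}\Phi')\,\theta',\qquad\varphi=\theta''+{}^t(\partial_J\Phi')\,\theta'. \]
Locally $\theta\cdot dI=q\,dx+\bet\cdot d\by+\varphi\cdot dJ$, so these formulas define a symplectic map. Its inverse is $\Psi$.
\end{proof}

\subsection{A horseshoe which executes controls}

\paraga Let $\mathcal S$ be a finite set of symbols.

\begin{lemma}\label{horse}
There are a compactly supported Gevrey vector field $X$ on $\R^3$, a compact hyperbolic invariant set $\mathcal H\subset\{|\eta|<r/4\}$ without equilibria, and compactly supported Gevrey functions $(\beta_s)_{s\in\mathcal S}$, with the following property. For every sequence $(s_j)$ in $\mathcal S$ there is an orbit $\eta_0(\tau)$ in $\mathcal H$ such that, for $0\le\tau\le1$,
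\[ \beta_s(\eta_0(j+\tau))=\begin{cases}\beta(\tau)&\text{if }s=s_j,\\0&\text{otherwise.}\end{cases} \]
\end{lemma}

\begin{proof}
Take a planar Smale horseshoe with one leg for each symbol. It is obtained by stretching and folding a square, so it is the time-one map of a smooth field $Z_\tau$ supported in a disc. We may assume that $Z_\tau=0$ for $\tau\notin[0.6,0.9]$. Horseshoes persist under $C^1$-small perturbations \cite{KH95}. After convolution with a Gevrey kernel of small support, we may thus assume that $Z$ is Gevrey and vanishes for $\tau\in[0,1/2]$.

On the product of $\T$ with the disc, let $X=\partial_\tau+Z_\tau$ and $\beta_s=\beta(\tau)\chi_s$. Here $\chi_s$ is a Gevrey function equal to $1$ on the part of the horseshoe with symbol $s$, and to $0$ on the other parts. Finally, embed this solid torus analytically in $\{|\eta|<r/4\}$, and cut off away from the suspended horseshoe $\mathcal H$.
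\end{proof}

\paraga Let $(g_s)_{s\in\mathcal S}$ be smooth functions of $z=(q,\varphi,x,J)$. A word $s_0\dots s_{\ell-1}$ defines a time-dependent Hamiltonian in these variables,
\begin{equation}\label{control}
\bar h(x,J)+\beta(\eps t-j)\,g_{s_j}(z),\qquad j\le\eps t\le j+1.
\end{equation}
We call its solutions on $[0,T]$, $T=\ell/\eps$, \emph{controlled solutions}. Each time interval of length $1/\eps$ is a \emph{step}. Now consider the autonomous perturbation
\begin{equation}\label{F}
F=\eps\big(y\cdot X(\eta)+\eta'\cdot y'\big)+\sum_{s\in\mathcal S}\beta_s(\eta)\,g_s(z),
\end{equation}
which does not depend on the word. For the moment we let $\by$ and $\bet$ take all real values.

\begin{proposition}\label{simul}
There is $C_*$, depending only on $X$, $\mathcal H$ and the $\beta_s$, with the following property. Let $z(t)$ be a controlled solution along which $|\bar h|+\max_s|g_s|\le\delta$. Then $z(t)$ is the $z$-component of a solution of $\bar h+y\cdot y'+Q''(y'')+F$ which satisfies, on $[0,T]$,
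\[ \eta\in\mathcal H,\qquad y'=0,\quad y''=\eta''=0,\qquad|y|\le C_*\delta\eps^{-1},\qquad|\eta'|\le C_*\delta\eps^{-2}. \]
\end{proposition}

\begin{proof}
Since $\dot y'=-\eps y'$, the set $\{y'=0,\ y''=\eta''=0\}$ is invariant. On this set
\[ \dot\eta=\eps X(\eta),\qquad\dot y=-\eps\,{}^tDX(\eta)\,y-\sum_sg_s(z)\nabla\beta_s(\eta),\qquad\dot\eta'=y+\eps\eta', \]
and $z$ follows the Hamiltonian $\bar h+\sum_s\beta_s(\eta(t))g_s$. Take $\eta(t)=\eta_0(\eps t)$, with $\eta_0$ given by Lemma~\ref{horse}. The equation for $z$ is then that of (\ref{control}), whatever $y$ and $\eta'$ may be.

In the time $\tau=\eps t$, the equation for $y$ is the adjoint of the variational equation of $X$, with a known forcing of size $O(\delta/\eps)$. The dual of the hyperbolic splitting is invariant under the adjoint equation. It consists of a contracted line and an expanded line, both annihilating $X$, and a neutral line on which $|y|$ is comparable to $|y\cdot X|$. Take the solution whose contracted and neutral components vanish at time $0$ and whose expanded component vanishes at time $T$. By variation of constants, its two hyperbolic components are $O(\delta/\eps)$, uniformly in $T$. Set
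\[ \eta'(t)=-\int_t^Te^{\eps(t-t')}y(t')\,dt'. \]
We now have a solution of the autonomous system, so the energy $\bar h+\eps\,y\cdot X+\sum_s\beta_sg_s$ is constant. As $y\cdot X=0$ at time $0$, this gives $y\cdot X=O(\delta/\eps)$ throughout. Hence $y=O(\delta/\eps)$ and $\eta'=O(\delta/\eps^2)$.
\end{proof}

\subsection{Choice of the harmonics}

We shall need to excite any resonance of order at most $K$, using a number of symbols that does not grow with $K$. Set $M=3N+1$ and $\kappa_0=6N^2+16N+1$.

\begin{lemma}\label{harm}
For $1\le K\le\eps^{-1}$ there are trigonometric polynomials
\[ \Theta_i(\varphi)=\operatorname{Re}\sum_{0<|\nu|\le K}c_{i,\nu}e^{2\pi\mathrm i\nu\cdot\varphi},\qquad|c_{i,\nu}|\le1,\quad1\le i\le M, \]
with the following property. Let $\varphi\in\T^N$ and $\varpi,e\in\R^N$, with $|\varpi|\le\eps^{-2}$ and $|e|=1$. Assume that some $\nu\in\Z^N$ satisfies
\[ 0<|\nu|\le K,\qquad|\nu\cdot\varpi|\le1/4,\qquad|\nu\cdot e|\ge\eps^N. \]
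Then
\[ \max_i\Big|\int_0^1\beta(\tau)\;e\cdot\nabla\Theta_i(\varphi+\tau\varpi)\,d\tau\Big|\ge\eps^{\kappa_0}. \]
\end{lemma}

\begin{proof}
Choose the $c_{i,\nu}$ independently and uniformly in the unit disc. The $i$-th integral equals $\operatorname{Re}\sum_\nu c_{i,\nu}a_\nu$, where
\[ a_\nu=2\pi\mathrm i\,(\nu\cdot e)\,e^{2\pi\mathrm i\nu\cdot\varphi}\int\beta(\tau)e^{2\pi\mathrm i\tau\nu\cdot\varpi}\,d\tau. \]
For $\nu$ as in the assumption, the last phase stays in $[-\pi/4,\pi/4]$ on the support of $\beta$, so $|a_\nu|\ge\eps^N$. For a given admissible triple $(\varphi,\varpi,e)$, the probability that all $M$ integrals have modulus at most $2\eps^{\kappa_0}$ is therefore $\lesssim\eps^{M(\kappa_0-N)}$.

The integrals are $\eps^{-N-3}$-Lipschitz functions of the triple. The set of admissible triples contains an $\eps^{\kappa_0+N+3}$-net with $\lesssim\eps^{-3N(\kappa_0+N+5)}$ points. Since
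\[ M(\kappa_0-N)-3N(\kappa_0+N+5)=1, \]
with positive probability the maximum exceeds $2\eps^{\kappa_0}$ at every point of the net. It then exceeds $\eps^{\kappa_0}$ at every admissible triple.
\end{proof}

\section{Geometric part}

We prove the existence of flat points in Section~\ref{s41} and describe the resonances near them in Section~\ref{s42}. Drifting solutions are built in Section~\ref{s43}, and the proofs are completed in Section~\ref{s44}.

\subsection{Flat points}\label{s41}

\paraga Flat points survive small changes of the function and of the coordinates.

\begin{lemma}\label{persist}
Let $I_*$ be a flat point of $h$. Every function sufficiently $C^{m+1}$-close to $h$ has a rational flat point of the same type close to $I_*$. In particular, $I_*$ is a limit of rational flat points of $h$.
\end{lemma}

\begin{proof}
By (F2) and (F3), the map $J\mapsto(\partial_x^j\bar h(0,J))_{1\le j<m}$ vanishes at $0$ and is a submersion there. It varies continuously in the $C^1$ topology when $h$ varies in the $C^{m+1}$ topology and the affine coordinates vary. So it keeps a zero $\tilde J$ near $0$. Move the origin to the critical point in $Y$ over $(0,\tilde J)$. Then $\partial_Yh(0)=0$ and (F2) hold, and all the other conditions are open. Finally, rational subspaces are dense in the Grassmannian.
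\end{proof}

\paraga The main step is a statement about jets.

\begin{proposition}\label{jets}
Let $p\ge1$ and $m=2p+2$. Let $h$ be a polynomial of degree at most $m$ for which $0$ is a regular point of index at least $4p+2$. Then $h$ is a limit of polynomials of degree at most $m$ for which $0$ is a flat point of type $(m,n-3p-8)$.
\end{proposition}

\begin{proof}
Write $W=\ker dh(0)$ and $Q=d^2h(0)$. We shall modify $h$ finitely many times, by arbitrarily small terms of degree between $3$ and $m$. These do not change $W$ or $Q$.

\medskip\noindent\emph{Step 1: choice of a direction.} The space $W$ contains a subspace $E_*\oplus E_1$ on which $Q$ vanishes identically, with $\dim E_*=3$ and $\dim E_1=4p-1$. For $v\in E_*$ let $D_v=d^3h(0)(v,\cdot,\cdot)$, and let $\lambda_1(v)\le\dots\le\lambda_{4p-1}(v)$ be the eigenvalues of $D_v$ on $E_1$. The functions $D_v(v,v)$ and $\lambda_{2p}(v)$ are continuous and odd in $v$. By the Borsuk--Ulam theorem they vanish together at some unit vector $v\in E_*$, which we now fix.

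For $i<2p$ we have $\lambda_i\le0\le\lambda_{4p-i}$, so the plane spanned by the two corresponding eigenvectors contains a non-zero $D_v$-isotropic vector. These $2p-1$ vectors and the middle eigenvector span a space $E\subset E_1$ with
\begin{equation}\label{E}
\dim E=2p,\qquad Q|_E=0,\qquad D_v|_E=0,\qquad Q(v,E)=0.
\end{equation}
Fix a linear form $x$ with $x(v)=1$ and $x|_E=0$.

\medskip\noindent\emph{Step 2: the reduced function.} Call a subspace $V\subset W\cap\ker x$ \emph{admissible} if $Q(v,V)=0$ and $Q|_V$ is non-degenerate. For small $t$, the restriction of $h$ to $tv+V$ then has a unique critical point $\gamma(t)$ near $0$, and $\gamma(t)=tv+O(t^2)$. Write
\[ \phi_V(t)=h(\gamma(t))-h(0),\qquad dh(\gamma(t))=\sum_{i\ge0}t^i\omega_i, \]
so that $\omega_0=dh(0)$ and $\omega_1=Q(v,\cdot)$. For $j\ge2$ let
\[ U_j=\{z\in\ker x:\ Q(z,V)=0,\ \omega_0(z)=\dots=\omega_{j-1}(z)=0\}. \]
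This is a subspace of $W$ of codimension at most $\dim V+j$.

Suppose that $\phi_V(t)=ct^{2j}+c't^{2j+1}+O(t^{2j+2})$, and let $Z\subset U_j$ be a subspace on which $Q$ is non-degenerate. Then $V\oplus Z$ is admissible, and we claim that
\begin{equation}\label{add}
\phi_{V\oplus Z}(t)=A(\zeta)\,t^{2j}+A'(\zeta)\,t^{2j+1}+O(t^{2j+2}),
\end{equation}
where
\[ A(z)=c+\omega_j(z)+\tfrac12Q(z,z),\qquad A'(z)=c'+\omega_{j+1}(z)+\tfrac12D_v(z,z), \]
and $\zeta$ is the critical point of $A$ on $Z$.

Indeed, for $z\in Z$ let $S(t,z)$ be the critical value of $h-h(0)$ on $tv+z+V$. At $z=0$, its value is $\phi_V(t)$ and its differential in $z$ is $dh(\gamma(t))$. Its Hessian in $z$ is the Schur complement of the $V$-block of $d^2h(\gamma(t))=Q+tD_v+O(t^2)$. As $Q(Z,V)=0$, this complement is again $Q+tD_v+O(t^2)$. Since $3j\ge2j+2$, the analytic function $t^{-2j}S(t,t^jz)$ equals $A(z)+tA'(z)+O(t^2)$. Taking its critical value in $z$ gives (\ref{add}).

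We shall also use the following remark. Let $\psi$ be a linear form vanishing on $\R v\oplus V$, and let $i\ge2$. Adding $x^i\psi$ to $h$ does not change $\gamma$, $\phi_V$, or the restriction of $D_v$ to $\ker x$. It adds $\psi$ to $\omega_i$ and leaves the other $\omega$'s unchanged.

\medskip\noindent\emph{Step 3: induction.} We show that for $j=2,\dots,p+1$, after a small modification of $h$ preserving (\ref{E}), there is an admissible $V$ with
\[ \dim V=j-2,\qquad\phi_V(t)=O(t^{2j}). \]
For $j=2$ take $V=\{0\}$, using $Q(v,v)=D_v(v,v)=0$.

Assume the statement for some $j\le p$. By adding a small multiple of $x^{2j}$ to $h$, we may assume that $c\ne0$. The codimension of $U_j$ in $W$ is at most $2j-2$, which is less than the index, so $Q$ takes both signs on $U_j$. Pick $z_1\in U_j$ with $Q(z_1,z_1)=2c$, and let
\[ E'=\{e\in E\cap U_j:\ Q(e,z_1)=D_v(e,z_1)=0\}. \]
The forms $x,\omega_0,\omega_1$ already vanish on $E$. So $E'$ is cut out of $E$ by at most $(j-2)+(j-2)+2$ linear conditions, and $\dim E'\ge2$. Also $E'\cap(\R v\oplus V)=\{0\}$, because $E'\subset\ker x$ is $Q$-orthogonal to $V$. By the remark in Step 2, a further small modification makes $\omega_j$ and $\omega_{j+1}$ independent on $E'$, without changing $U_j$, $E'$, $c$ or $c'$.

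For $\zeta\in z_1+E'$, (\ref{E}) gives $Q(\zeta,\zeta)=2c$ and $D_v(\zeta,\zeta)=D_v(z_1,z_1)$. We can choose such a $\zeta$ with
\[ \omega_j(\zeta)=-2c,\qquad\omega_{j+1}(\zeta)=-c'-\tfrac12D_v(z_1,z_1). \]
Then $\zeta$ is the critical point of $A$ on $Z=\R\zeta$, and $A(\zeta)=A'(\zeta)=0$. By (\ref{add}), the space $V\oplus\R\zeta$ satisfies the statement for $j+1$.

\medskip\noindent\emph{Step 4: conclusion.} We now have $\dim V=p-1$ and $\phi_V=O(t^m)$. The space $U_{p+1}$ has codimension at most $2p$ in $W$, so it contains a six-dimensional subspace $Z$ of signature $(3,3)$. Replace $V$ by $V\oplus Z$. By (\ref{add}), we still have $\phi_V=O(t^m)$.

Choose a complement $V'$ of $V$ in $\ker x$, and linear coordinates $Y$ on $V$ and $J$ on $V'$. Then $d=p+6$ and $N=n-p-6$. Since $n\ge8p+5$, we have $\sigma=N-m=n-3p-8\ge2$. Condition (F1) holds, and
\[ \bar h(t,0)=h(0)+\phi_V(t),\qquad\partial_J\bar h(t,0)=\sum_it^i\,\omega_i|_{V'}. \]
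The first identity gives (F2). The forms $\omega_0$ and $\omega_1$ vanish on $\R v\oplus V$, and they are independent because $Q|_W$ is non-degenerate. So they are independent on $V'$. By the remark in Step 2, a last small modification makes $\omega_0,\dots,\omega_{m-1}$ independent on $V'$, which is (F3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmpreva}]
Openness follows from Lemma~\ref{persist}. Fix $p$ with $4p+2\le(n-1)/2$; for larger $p$ there is nothing to prove.

The Taylor coefficients of $\bar h$ up to order $m$ are rational functions of the $m$-jet of $h$ and of the matrix of the coordinates. By the Tarski--Seidenberg theorem, the $m$-jets of flat points of the given type form a semi-algebraic set. Hence the jets of index at least $4p+2$ which are not of this kind also form a semi-algebraic set $\mathcal Z$. Regular jets are dense, so Proposition~\ref{jets} shows that $\mathcal Z$ has empty interior. It therefore has measure zero.

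For fixed $I$, the map sending $P$ to the $m$-jet of $h_0+P$ at $I$ is affine and surjective, since $m\le n$. So for almost every $P$ this jet avoids $\mathcal Z$, for all $p$ and all $I$ in a countable dense subset of $B$.
\end{proof}

\subsection{Resonances along a path}\label{s42}

From now on $I_*$ is a rational flat point, $h(I_*)=0$, and we use the coordinates of Lemma~\ref{normal}. By (F2) and (F3), the set
\[ \Sigma=\{J:\ \partial_x^j\bar h(0,J)=0,\ 0\le j<m\} \]
is, near $0$, a manifold of dimension $\sigma$ through $0$. On it the vectors
\[ \Omega(J)=\partial_J\bar h(0,J),\qquad\Omega'(J)=\partial_x\partial_J\bar h(0,J) \]
are independent. We use two classical facts from the geometry of numbers \cite{Cas59}.
\begin{itemize}
\item The vectors $\xi\in\R^{\sigma-1}$ such that $\inf_{j\ge1}j^{1/(\sigma-1)}\operatorname{dist}(j\xi,\Z^{\sigma-1})>0$ are dense. They are called badly approximable.
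\item (Mahler) If the polar of a symmetric convex body $\mathcal C\subset\R^N$ contains no non-zero integer point, then $N!\,\mathcal C$ contains $N$ independent integer points.
\end{itemize}

\begin{lemma}\label{path}
There are a smooth compact arc $\Gamma\subset\Sigma\cap\{|J|<r/8\}$ with distinct endpoints, and a constant $C_0$, with the following property. Let $\rho$ be small, $K=C_0\rho^{-1/\sigma}$ and $J_*\in\Gamma$. Then $\R^N$ is spanned by integer vectors $\nu$ such that $|\nu|\le K$ and such that, whenever $|J-J_*|\le\rho^2$, the equation
\[ \nu\cdot\partial_J\bar h(x,J)=0 \]
has a solution $x\in[-\rho,\rho]$.
\end{lemma}

\begin{proof}
For $J\in\Sigma$, the point $I=\Phi(0,0,J)$ lies in $\{h=0\}$, and $dh(I)=\Omega(J)\cdot dJ$. Regularity of $I_*$ means that $I\mapsto[dh(I)]$ is an immersion of $\{h=0\}$ into projective space near $I_*$. So $J\mapsto[\Omega(J)]$ is an immersion of $\Sigma$. After reordering the components, we may assume that $\Omega_1\ne0$ and that $(\Omega_2/\Omega_1,\dots,\Omega_{\sigma+1}/\Omega_1)$ are local coordinates on $\Sigma$. Let $\Gamma$ be a short arc on which the first of these coordinates varies, while the others form a fixed badly approximable vector $\xi$.

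Fix $J_*\in\Gamma$, and write $\Omega,\Omega'$ for the values at $J_*$. Uniformly in $J_*$,
\begin{equation}\label{dioph}
|l-t\Omega|\gtrsim(1+|t|)^{-1/(\sigma-1)},\qquad l\in\Z^N\setminus\{0\},\quad t\in\R.
\end{equation}
To see this, call the left side $\delta$ and assume $\delta\le1$. If $l_1=0$, then $|t|\lesssim\delta$, and so $1\le|l|\lesssim\delta$. If $l_1\ne0$, then $|l_1|\lesssim1+|t|$ and $\operatorname{dist}(l_1\xi,\Z^{\sigma-1})\lesssim\delta$.

Let $K_0=A\rho^{-1/\sigma}$ and
\[ \mathcal C=\{\nu\in\R^N:\ |\nu|\le K_0,\ |\nu\cdot\Omega|\le K_0\rho\}. \]
Every point of the polar of $\mathcal C$ lies within $1/K_0$ of some $t\Omega$ with $|t|\le1/(K_0\rho)$. If such a point is a non-zero integer vector, (\ref{dioph}) gives, for small $\rho$,
\[ A^{-1}\rho^{1/\sigma}\gtrsim A^{1/(\sigma-1)}\rho^{1/\sigma}, \]
with a constant independent of $A$. We fix $A$ so large that this is false. Then $N!\,\mathcal C$ contains independent integer vectors $\nu^1,\dots,\nu^N$.

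Let $u$ be the unit vector along the component of $\Omega'$ orthogonal to $\Omega$, so that $u\cdot\Omega'\gtrsim1$. Let $A'$ be a large constant. Rounding the coordinates of $A'K_0u$ in the basis $(\nu^i)$, we get an integer vector $\nu^0\in A'K_0u+N\cdot N!\,\mathcal C$. The vectors $\nu^0$ and $\nu^0+\nu^i$ span $\R^N$ and belong to $A'K_0u+(N+1)!\,\mathcal C$. For $A'$ large enough, each of them satisfies
\[ |\nu|\lesssim K_0,\qquad|\nu\cdot\Omega|\le(N+1)!\,K_0\rho,\qquad\nu\cdot\Omega'\ge2(N+1)!\,K_0. \]
For $|x|\le\rho$ and $|J-J_*|\le\rho^2$ we have
\[ \nu\cdot\partial_J\bar h(x,J)=\nu\cdot\Omega+x\,\nu\cdot\Omega'+O(K_0\rho^2). \]
This takes opposite signs at $x=\rho$ and $x=-\rho$.
\end{proof}

\subsection{Drifting solutions}\label{s43}

\paraga By Taylor's formula there is $C_1$, independent of $\rho$, such that
\begin{equation}\label{tube}
|\bar h|\le C_1\rho^m,\qquad|\partial_x\bar h|\le C_1\rho^{m-1}
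\end{equation}
on the tube $\mathcal T=\{|x|\le2\rho,\ \operatorname{dist}(J,\Gamma)\le\rho^m\}$. We take the set of symbols
\[ \mathcal S=\{-1,0,1\}\times\{-1,1\}\times\{0,\pm1,\dots,\pm M\}, \]
which depends only on $N$. This determines the constant $C_*$ of Proposition~\ref{simul}. Fix $\lambda>0$ with $4C_*C_1\lambda<r/8$, and set
\begin{equation}\label{param}
\rho^m=\lambda\eps^2,\qquad K=C_0\rho^{-1/\sigma},\qquad0<\mu\le\eps^{\kappa_1},\qquad\kappa_1=\kappa_0+2N+10.
\end{equation}
Note that $K\lesssim\eps^{-a}\le\eps^{-1/4}$, where $a=2/(m\sigma)$. Let $\Theta_1,\dots,\Theta_M$ be given by Lemma~\ref{harm}, and put $\Theta_0=0$ and $\Theta_{-i}=-\Theta_i$. The controls are
\begin{equation}\label{g}
g_{(u,v,i)}=-u\,\eps^3q+v\,C_1\rho^{m-1}x+\mu\,\Theta_i(\varphi).
\end{equation}

\begin{proposition}\label{steer}
There is a controlled solution on an interval $[0,T]$, with
\[ T\lesssim\mu^{-1}\eps^{-\kappa_0-3}, \]
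along which $(x,J)\in\mathcal T$ and $|q|\lesssim\eps^{1/2}$, and such that $J$ goes from one endpoint of $\Gamma$ to within $\eps^4$ of the other.
\end{proposition}

\begin{proof}
During a step with symbol $(u,v,i)$, in the time $\tau\in[0,1]$, the equations are
\begin{align*}
\frac{dx}{d\tau}&=u\,\eps^2\beta,&\frac{dq}{d\tau}&=\eps^{-1}\big(\partial_x\bar h+v\,C_1\rho^{m-1}\beta\big),\\
\frac{dJ}{d\tau}&=-\mu\eps^{-1}\beta\,\nabla\Theta_i(\varphi),&\frac{d\varphi}{d\tau}&=\eps^{-1}\partial_J\bar h.
\end{align*}
We start at an endpoint of $\Gamma$, with $x=q=0$ and $\varphi=0$, and choose the symbols one after the other.

\medskip\noindent\emph{Control of $q$.} Neither $q$ nor $v$ appears in the equations for $(x,J,\varphi)$. At each step we choose $v$ with $vq\le0$. Let $\Delta=C_1\rho^{m-1}/\eps$, so that $\Delta\lesssim\eps^{1-2/m}\le\eps^{1/2}$. As long as $(x,J)\in\mathcal T$, (\ref{tube}) shows that the increment of $q$ over a step lies between $0$ and $2v\Delta$. Hence $|q|\le2\Delta$ at the end of each step, and $|q|\le4\Delta$ at all times.

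\medskip\noindent\emph{One move.} Suppose that $|x|\le2\rho$, and that $J$ is at distance $R\in[\eps^4,2\eps^4]$ from a point $J_*\in\Gamma$. We show that, in at most $\eps^{-2}$ steps and without leaving $\mathcal T$, this distance can be reduced by $\mu\eps^{\kappa_0}$.

Let $e=(J_*-J)/R$. Among the vectors of Lemma~\ref{path} choose $N$ independent ones. Their determinant is a non-zero integer, so one of them, $\nu$, satisfies $|\nu\cdot e|\gtrsim K^{1-N}$. In particular $|\nu\cdot e|\ge\eps^N$. Let $x_*\in[-\rho,\rho]$ solve $\nu\cdot\partial_J\bar h(x_*,J)=0$.

A step with $i=0$ leaves $J$ fixed and changes $x$ by $u\eps^2$. After at most $3\rho\eps^{-2}$ such steps we have $|x-x_*|\le\eps^2$. The vector $\varpi=\eps^{-1}\partial_J\bar h(x,J)$ then satisfies $|\varpi|\lesssim\eps^{-1}$ and $|\nu\cdot\varpi|\lesssim K\eps$. By Lemma~\ref{harm}, at the current value $\varphi_0$ of $\varphi$ there is $i\in\{\pm1,\dots,\pm M\}$ such that
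\[ -\int_0^1\beta(\tau)\;e\cdot\nabla\Theta_i(\varphi_0+\tau\varpi)\,d\tau\ge\eps^{\kappa_0}. \]
Perform one step with this $i$ and with $u=0$. We have $|\nabla\Theta_i|\lesssim\eps^{-N-1}$ and $|\nabla^2\Theta_i|\lesssim\eps^{-N-2}$. So during this step $J$ varies by $O(\mu\eps^{-N-2})$, and $\varphi(\tau)=\varphi_0+\tau\varpi+O(\mu\eps^{-N-3})$. By (\ref{param}), the total increment $\delta J$ satisfies
\[ e\cdot\delta J\ge\mu\eps^{\kappa_0-1}-O(\mu^2\eps^{-2N-6})\ge2\mu\eps^{\kappa_0},\qquad|\delta J|^2\lesssim\mu\eps^{\kappa_0+6}. \]
Since $R\ge\eps^4$, it follows that
\[ |J_*-J-\delta J|^2=R^2-2R\,e\cdot\delta J+|\delta J|^2\le(R-\mu\eps^{\kappa_0})^2. \]
Throughout the move, $|x|\le2\rho$ and $|J-J_*|\le3\eps^4\le\rho^m$.

\medskip\noindent\emph{Following the arc.} Mark $O(\eps^{-4})$ points on $\Gamma$, from one endpoint to the other, with consecutive points at distance at most $\eps^4$. Take them in turn as the target $J_*$, passing to the next one as soon as $|J-J_*|<\eps^4$. Each target requires at most $2\eps^{4-\kappa_0}\mu^{-1}$ moves, and each move lasts a time at most $\eps^{-3}$. This gives the bound on $T$.
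\end{proof}

\subsection{Proof of Theorem~\ref{thmG} and Theorem~\ref{thmC}}\label{s44}

By Lemma~\ref{persist} we may assume that the flat point is rational. Choose $r$ so small that $\Psi$ is defined on $\mathcal V_{2r}$ and sends it into $\T^n\times U$. Let $\chi$ be a Gevrey function independent of $\varphi$, with compact support in $\mathcal V_r$ and equal to $1$ on $\mathcal V_{3r/4}$. To a function $F$ we associate the perturbation
\[ f=(\chi F)\circ\Psi^{-1}, \]
extended by zero. It is enough to obtain perturbations of size $\lesssim\eps$, since $\eps$ can then be divided by a constant.

\medskip\noindent\emph{Proof of (i).} Let $F$ be given by (\ref{F}) and (\ref{g}). Along the solution of Proposition~\ref{steer},
\[ |\bar h|+\max_s|g_s|\le3C_1\rho^m+\eps^3|q|+O(\mu K^N)\le4C_1\lambda\eps^2. \]
Proposition~\ref{simul} and the choice of $\lambda$ give a solution of the autonomous system with $|\eta|<r/4$, $|\eta'|<r/8$ and $|y|\lesssim\eps$. Since $x$, $q$ and $\operatorname{dist}(J,\Gamma)$ tend to $0$ with $\eps$, this solution stays in $\mathcal V_{3r/4}$. Its image under $\Psi$ is thus a solution of $h+f$. As $J$ is an affine function of $I$, we have $|I(T)-I(0)|\gtrsim1$.

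It remains to choose $\mu$. Note that $\rho^{m-1}\lesssim\eps$. In the Gevrey case, Lemma~\ref{gevrey} gives constants $L$ and $C_2$ such that
\[ |f|_{\alpha,L}\lesssim\eps+\mu\exp(C_2K^{1/\alpha}). \]
When $h$ is analytic, it gives this for every $L$. We take $\mu=\eps^{\kappa_1}\exp(-C_2K^{1/\alpha})$. Then $|f|_{\alpha,L}\lesssim\eps$, and
\[ \log T\lesssim K^{1/\alpha}+|\log\eps|\lesssim\eps^{-a/\alpha}. \]
In the $C^k$ case we have $|f|_k\lesssim\eps+\mu K^{N+k}$, and we take $\mu=\eps^{\kappa_1}K^{-k}$. Then $|f|_k\lesssim\eps$ and $T\lesssim\eps^{-\kappa_0-\kappa_1-3-ak}$. Since $N\le n$, the exponent $\kappa_0+\kappa_1+3$ is bounded in terms of $n$.

\medskip\noindent\emph{Proof of (ii).} Take $F=-\eps q$. The solution starting at the origin has $\by=\bet=0$, $J=0$ and
\[ x(t)=\eps t,\qquad q(t)=\eps^{-1}\bar h(\eps t,0). \]
By (F2), $|q|\lesssim|x|^m/\eps$. For a small constant $c'$, the solution therefore stays in $\mathcal V_{3r/4}$ until the time $T=c'\eps^{1/m-1}$. At that time $|I(T)-I(0)|\gtrsim x(T)=c'\eps^{1/m}$. \qed

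\appendix
\section{Technical estimates}

We collect here the facts on Gevrey functions used above. Locally, the $\alpha$-Gevrey class is stable under products, derivation and composition, and the implicit function theorem holds in it \cite{Kom79}. For $\alpha>1$ it contains cut-off functions. A compactly supported Gevrey function of order $\alpha'<\alpha$ has finite $(\alpha,L)$-norm for every $L$.

\paraga The first lemma was used for the normal form.

\begin{lemma}\label{morse}
Let $h(\xi,Y)$ be smooth, Gevrey or analytic near $0$, with $\partial_Yh(0)=0$ and $A_0=\frac12\partial_Y^2h(0)$ invertible. There is a local change of variables $(\xi,Y)\mapsto(\xi,\by)$, of the same regularity, such that $h=\bar h(\xi)+A_0\by\cdot\by$.
\end{lemma}

\begin{proof}
Let $Y(\xi)$ be the critical point, and put $Z=Y-Y(\xi)$. Taylor's formula with integral remainder gives $h=\bar h(\xi)+A(\xi,Z)Z\cdot Z$, where $A$ is symmetric, has the regularity of $h$, and equals $A_0$ at the origin. The matrix $R=(A_0^{-1}A)^{1/2}$, defined by the binomial series, is an analytic function of $A$ and satisfies ${}^tRA_0R=A$. Take $\by=RZ$.
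\end{proof}

\paraga The second lemma bounds the perturbation.

\begin{lemma}\label{gevrey}
Let $g$ be a Gevrey function of order $\alpha'<\alpha$ with compact support in $\mathcal V_r$. There are $L,C>0$ such that, for all $\nu\in\Z^N$,
\[ \big|(g\,e^{2\pi\mathrm i\nu\cdot\varphi})\circ\Psi^{-1}\big|_{\alpha,L}\le C\exp(C|\nu|^{1/\alpha}). \]
If $\Psi$ is analytic, $L$ can be prescribed.
\end{lemma}

\begin{proof}
We use the composition estimate of \cite[Proposition~A.1]{MS02}: if each component $u_i$ of a map $u$ satisfies
\[ \sum_{l\ne0}L^{|l|\alpha}(l!)^{-\alpha}\sup|\partial^lu_i|\le L_1^\alpha, \]
then $|G\circ u|_{\alpha,L}\le|G|_{\alpha,L_1}$. For $u=\Psi^{-1}$, restricted to $\Psi(\mathcal V_r)$, these sums are finite for small $L$. They are finite for every $L$ if $\Psi$ is analytic. So the hypothesis holds for some $L_1$. The norm $|\cdot|_{\alpha,L_1}$ is submultiplicative, it is finite on $g$, and
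\[ |e^{2\pi\mathrm i\nu\cdot\varphi}|_{\alpha,L_1}=\prod_{j=1}^N\sum_{l\ge0}\Big(\frac{(L_1(2\pi|\nu_j|)^{1/\alpha})^l}{l!}\Big)^{\alpha}\le\exp\Big(\alpha L_1\sum_{j=1}^N(2\pi|\nu_j|)^{1/\alpha}\Big).\qedhere \]
\end{proof}

\begin{thebibliography}{BMM22}
\bibitem[Bar24]{Bar24} S. Barbieri, \emph{Semi-algebraic geometry and generic Hamiltonian stability}, arXiv:2402.10707.
\bibitem[BMM22]{BMM22} S. Barbieri, J.-P. Marco, J. E. Massetti, \emph{Analytic smoothing and Nekhoroshev estimates for H\"older steep Hamiltonians}, arXiv:2209.00612.
\bibitem[Bou10]{Bou10} A. Bounemoura, \emph{Nekhoroshev estimates for finitely differentiable quasi-convex Hamiltonians}, J. Differential Equations 249 (2010).
\bibitem[Bou11]{Bou11} A. Bounemoura, \emph{Effective stability for Gevrey and finitely differentiable prevalent Hamiltonians}, Comm. Math. Phys. 307 (2011). Statements are quoted from arXiv:1011.5471.
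\bibitem[BF17]{BF17} A. Bounemoura, J. F\'ejoz, \emph{Hamiltonian perturbation theory for ultra-differentiable functions}, arXiv:1710.01156.
\bibitem[BK14]{BK14} A. Bounemoura, V. Kaloshin, \emph{Generic fast diffusion for a class of non-convex Hamiltonians with two degrees of freedom}, Mosc. Math. J. 14 (2014).
\bibitem[BM11]{BM11} A. Bounemoura, J.-P. Marco, \emph{Improved exponential stability for near-integrable quasi-convex Hamiltonians}, Nonlinearity 24 (2011).
\bibitem[BN12]{BN12} A. Bounemoura, L. Niederman, \emph{Generic Nekhoroshev theory without small divisors}, Ann. Inst. Fourier 62 (2012).
\bibitem[Cas59]{Cas59} J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.
\bibitem[CM26]{CM26} O. Cosserat, J.-P. Marco, \emph{Nearly optimal uniform lower bounds of the splitting in analytic near-integrable Hamiltonian systems}, arXiv:2612.22058.
\bibitem[GT17]{GT17} V. Gelfreich, D. Turaev, \emph{Arnold diffusion in a priori chaotic symplectic maps}, Comm. Math. Phys. 353 (2017).
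\bibitem[GCB16]{GCB16} M. Guzzo, L. Chierchia, G. Benettin, \emph{The steep Nekhoroshev's theorem}, Comm. Math. Phys. 342 (2016).
\bibitem[HSY92]{HSY92} B. Hunt, T. Sauer, J. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992).
\bibitem[KH95]{KH95} A. Katok, B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.
\bibitem[Kom79]{Kom79} H. Komatsu, \emph{The implicit function theorem for ultradifferentiable mappings}, Proc. Japan Acad. Ser. A 55 (1979).
\bibitem[LM05]{LM05} P. Lochak, J.-P. Marco, \emph{Diffusion times and stability exponents for nearly integrable analytic systems}, Cent. Eur. J. Math. 3 (2005).
\bibitem[LN92]{LN92} P. Lochak, A. Neishtadt, \emph{Estimates of stability time for nearly integrable systems with a quasiconvex Hamiltonian}, Chaos 2 (1992).
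\bibitem[MS02]{MS02} J.-P. Marco, D. Sauzin, \emph{Stability and instability for Gevrey quasi-convex near-integrable Hamiltonian systems}, Publ. Math. IH\'ES 96 (2002).
\bibitem[MS04]{MS04} J.-P. Marco, D. Sauzin, \emph{Wandering domains and random walks in Gevrey near-integrable systems}, Ergodic Theory Dynam. Systems 24 (2004).
\bibitem[Moe02]{Moe02} R. Moeckel, \emph{Generic drift on Cantor sets of annuli}, Contemp. Math. 292 (2002).
\bibitem[Nek73]{Nek73} N. N. Nekhoroshev, \emph{Stable lower estimates for smooth mappings and for gradients of smooth functions}, Math. USSR Sb. 19 (1973).
\bibitem[Nek77]{Nek77} N. N. Nekhoroshev, \emph{An exponential estimate of the time of stability of nearly integrable Hamiltonian systems}, Russian Math. Surveys 32 (1977).
\bibitem[Nek79]{Nek79} N. N. Nekhoroshev, \emph{An exponential estimate of the time of stability of nearly integrable Hamiltonian systems II}, Trudy Sem. Petrovsk. 5 (1979).
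\bibitem[Nie07]{Nie07} L. Niederman, \emph{Prevalence of exponential stability among nearly integrable Hamiltonian systems}, Ergodic Theory Dynam. Systems 27 (2007).
\bibitem[P\"os93]{Pos93} J. P\"oschel, \emph{Nekhoroshev estimates for quasi-convex Hamiltonian systems}, Math. Z. 213 (1993).
\bibitem[YL26]{YL26} B. Yu, Y. Li, \emph{Sharp Nekhoroshev stability estimates for Hamiltonians with an indefinite integrable part}, arXiv:2612.44291.
\bibitem[ZZ17]{ZZ17} J. Zhang, K. Zhang, \emph{Improved stability for analytic quasi-convex nearly integrable systems and optimal speed of Arnold diffusion}, Nonlinearity 30 (2017).
\bibitem[Zha11]{Zha11} K. Zhang, \emph{Speed of Arnold diffusion for analytic Hamiltonian systems}, Invent. Math. 186 (2011).
\end{thebibliography}

\end{document}
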